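\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\K{\mathbf{K}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\hA{\widehat A}
\def\sd{\mathbin{\triangle}}
\def\Search{{\sf Search}}
\def\Blossom{{\sf Blossom}}
\def\Expand{{\sf Expand}}
\def\Augment{{\sf Augment}}

\title{A Faster Algorithm for Weighted Linear Matroid Parity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Iwata and Kobayashi showed that a minimum-weight parity base of an $m\times n$ matrix can be found with $O(n^3m)$ arithmetic operations. We give a deterministic algorithm that needs $O(nm^{2.5286}\log n)$ arithmetic operations over any field. A variant of it runs in strongly polynomial time over the rationals. The algorithm is a primal-dual method in which each blossom carries its own basis, so that no auxiliary vertices are needed and the search is never restarted between two augmentations.
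\end{abstract}

\section{Introduction}

Given a matroid whose ground set is divided into pairs, the matroid parity problem asks for a largest independent union of pairs. It contains both matching and matroid intersection. It is intractable in the oracle model \cite{JK82}, but Lov\'asz \cite{Lov81} solved it in polynomial time for linear matroids. For a matroid represented by an $m\times n$ matrix, Gabow and Stallmann \cite{GS86} obtained the bound $O(nm^\omega)$, where $\omega$ is the exponent of matrix multiplication. Cheung, Lau, and Leung \cite{CLL14} gave a randomized $O(nm^{\omega-1})$ algorithm, and Hamada and Iwata \cite{HI26} recently gave a deterministic $O(nm^2)$ algorithm.

Progress on the weighted problem has been slower. The algebraic algorithms of \cite{CGM92,CLL14} are randomized and pseudopolynomial. Polynomial algorithms were found by Iwata and Kobayashi \cite{IK} and, independently, by Pap \cite{Pap13}. The algorithm of \cite{IK} performs $O(n^3m)$ arithmetic operations, and to our knowledge this is still the best bound for arbitrary weights. Over $\Q$, no bound is known on the size of the numbers it produces. Iwata and Kobayashi therefore run it modulo a sequence of primes, whose length depends on the encoding length of the matrix.

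This paper improves both results. We find a minimum-weight parity base deterministically with $O(nm^{2.5286}\log n)$ field operations and $O(nm^2\log^2n)$ further steps (Theorem~\ref{th:main}). Since $n\ge m$, this is polynomially faster for all shapes of the matrix, and it is nearly linear in $n$. Without fast matrix multiplication, the number of field operations is $O(nm^3\log n)$. We also show that the problem over $\Q$ is solvable in strongly polynomial time (Theorem~\ref{th:rational}).

Our algorithm has the overall form of the weighted matching algorithm of Edmonds \cite{Edm65}, and like \cite{IK} it starts by splitting the weights. The main difference from \cite{IK} is the dual solution. We attach to each blossom a basis of its coordinate space, and we change this basis by elementary operations between elements of equal potential. These operations take the place of the transforms of \cite{GS86} and of the buds and tips of \cite{IK}. They are in the spirit of Murota's combinatorial relaxation \cite{Mur95}; see \cite{FH19} for the case of matroid intersection. After a lexicographic perturbation of the weights, the vertices reached by the search have distinct levels, which rules out cancellation along search paths. Lemma~\ref{lem:complete} is modeled on \cite[Lemma 9.2]{IK}. The implementation uses heaps with offsets as in \cite{GMG86} and lazy rank-one updates as in \cite{San04}.

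Two limitations should be stated. First, the natural target is $O(nm^\omega)$, the bound known for weighted linear matroid intersection \cite{GX96}, and we do not reach it. Our search alternates between reading entries of a matrix and adaptively chosen rank-one updates, and this determines the exponent. Second, the perturbation adds $O(n)$ bits to the weights. This costs nothing in the arithmetic model, and Corollary~\ref{cor:word} shows that a polynomial improvement remains on a word RAM.

\section{The Minimum-Weight Parity Base Problem}
\label{sec:problem}

Let $A$ be an $m\times n$ matrix of rank $m$ over a field $\K$, with $m$ even. Its columns are indexed by a set $V$ of \emph{vertices}, which is divided into pairs called \emph{lines}. Each line $\ell\in L$ has a real weight $w_\ell$. A \emph{parity set} is a union $X$ of lines, and $w(X)$ is their total weight. It is a \emph{parity base} if $|X|=m$ and $\det A[X]\ne0$. We seek a parity base of minimum weight.

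We replace $w_\ell$ by $(w_\ell,\chi_\ell)\in\Gamma:=\R\times\R^L$, where $\chi_\ell$ is a unit vector and $\Gamma$ is ordered lexicographically. A solution that is optimal for the new weights is optimal for the old ones. The new weights are linearly independent, so distinct parity sets have distinct weights. The \emph{signature} of $\sum_\ell c_\ell w_\ell$, with integers $c_\ell$, is the union of the lines with $c_\ell$ odd.

Let $(e_v)_{v\in V}$ be the standard basis of $\K^V$. A \emph{frame} is any basis $(f_v)_{v\in V}$ of $\K^V$, and $\hA$ is the matrix with columns $Af_v$. Taking exterior products in a fixed order, define $c(X,J)$ by
$\bigwedge_{v\in X}e_v=\sum_Jc(X,J)\bigwedge_{v\in J}f_v$. For $|X|=m$ we have
\begin{equation}\label{eq:det}
\det A[X]=\sum_Jc(X,J)\det\hA[J].
\end{equation}

We need an analogue of this formula for sets $Z$ of size $m\pm1$. If $|Z|=m+1$, let $z_Z=\sum_{v\in Z}\pm\det A[Z-v]\,e_v$ be the vector in the kernel of $A$ given by Cramer's rule, and let $\zeta_Z(v)$ be its coordinate at $f_v$. If $|Z|=m-1$, let $\zeta_Z(v)=\det(A[Z],Af_v)$. In both cases multilinearity gives
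\begin{equation}\label{eq:zeta}
\zeta_Z(v)=\sum_J\pm c(Z,J)\det\hA[J\sd\{v\}],
\end{equation}
where the determinant of a nonsquare matrix is read as zero.

Fix a \emph{potential} $p:V\to\Gamma$. An unqualified \emph{base} is a column base of $\hA$. Let $\beta$ be the least value of $p(B)=\sum_{v\in B}p(v)$ over all bases, and call a base attaining it \emph{minimum}. Given a base $B$, put $C=\hA[B]^{-1}\hA[V\setminus B]$. We call the vertices in $B$ \emph{rows} and the others \emph{columns}; these are the two \emph{sides}. A row $x$ and a column $y$ form an \emph{edge} if $C_{xy}\neq0$. The \emph{level} $\lambda(v)$ is $-p(v)$ for a row and $p(v)$ for a column. The \emph{slack} of a row $x$ and a column $y$ is $\lambda(x)+\lambda(y)$. Thus $B$ is minimum if and only if no edge has negative slack. An edge of slack zero is \emph{tight}.

The \emph{height} of $Z$ is the maximum, over all $v$ with $\zeta_Z(v)\ne0$, of $p(v)$ if $|Z|=m+1$ and of $-p(v)$ if $|Z|=m-1$. A vertex is \emph{eligible} for $Z$ if it is a column in the first case or a row in the second.

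\begin{lemma}\label{lem:change}
Replacing $f_y$ by $f_y+\alpha f_x$, where $x\neq y$ and $p(x)\le p(y)$, changes neither $\beta$ nor any height. If $B$ is minimum, every finite height is attained by an eligible vertex.
\end{lemma}
\begin{proof}
A minor $\det\hA[J]$ changes only by a multiple of $\det\hA[J-y+x]$, so $\beta$ does not decrease. If $|Z|=m+1$, only $\zeta_Z(x)$ changes, by a multiple of $\zeta_Z(y)$. If $|Z|=m-1$, only $\zeta_Z(y)$ changes, by a multiple of $\zeta_Z(x)$. So no height increases. The inverse replacement has the same form, which proves the first claim.

For the second, $\zeta_Z(x)=-\sum_yC_{xy}\zeta_Z(y)$ for each row $x$ if $|Z|=m+1$, and $\zeta_Z(y)=\sum_xC_{xy}\zeta_Z(x)$ for each column $y$ if $|Z|=m-1$. Moreover, $C_{xy}\ne0$ implies $p(x)\le p(y)$.
\end{proof}

\begin{lemma}\label{lem:exchange}
Let $B$ be minimum, and let $u_1a_1,\dots,u_ka_k$ be disjoint tight edges with $\lambda(u_i)\ne\pm\lambda(u_j)$ for $i\ne j$. Then $B\sd\{u_1,a_1,\dots,u_k,a_k\}$ is a minimum base.
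\end{lemma}
\begin{proof}
The levels of the $2k$ vertices sum to zero, so the exchange preserves $p(B)$. For the same reason, a nonzero term in the corresponding minor of $C$ uses tight edges only. The given edges are the only tight edges among these vertices, so there is exactly one nonzero term.
\end{proof}

\section{Algorithm Outline}

The algorithm maintains a frame, a potential, and a minimum base $B$. Initially $f_v=e_v$, each line $\ell=\{a,b\}$ has $p(a)=w_\ell$ and $p(b)=0$, and $B$ is found greedily. A line with exactly one vertex in $B$ is a \emph{source}. The number of sources is even and at most $m$.

The computation is divided into \emph{stages}. A stage chooses one source as the \emph{root}; the other sources are \emph{idle}. It grows a tree of tight edges from the root, creating and expanding blossoms and changing the potential on the way. When the tree reaches an idle line, an exchange along the tree path removes two sources and ends the stage. When no source is left, an optimal parity base is read off from the blossoms.

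Sections~\ref{sec:blossoms} and \ref{sec:dual} define the dual solution and prove the optimality criterion. Section~\ref{sec:search} describes a stage, and Section~\ref{sec:validity} proves it correct. Section~\ref{sec:complexity} gives the implementation and the main theorems.

\section{Blossoms}
\label{sec:blossoms}

We keep a partition of $V$ into \emph{nodes}. A node is a line or a \emph{blossom}, and a blossom is the union of two or more former nodes, its \emph{children}. Each $f_v$ is supported on the node containing $v$.

A node $H$ has a \emph{center} $Y_H\subseteq H$ of odd size, numbers $d_H$ and $q_H\ge0$, and a \emph{route} $X_H(v)$ for each $v\in H$. Put $\sigma(v)=-p(v)$ for $v\in Y_H$ and $\sigma(v)=p(v)$ for $v\in H\setminus Y_H$. Then $\sigma(J\sd Y_H)=p(J)-p(Y_H)$ for $J\subseteq H$. We use the following conditions.
\begin{description}
\item[(BL1)] The routes are distinct parity subsets of $H$, and $\sigma(v)=w(X_H(v))-d_H$.
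\item[(BL2)] If $X\subseteq H$ is a parity set and $c(X,J)\ne0$, then
\[\sigma(J\sd Y_H)+(|J\sd Y_H|-1)\,q_H\le w(X)-d_H.\]
\item[(BL3)] $c(X_H(v),Y_H\sd\{v\})\ne0$ for each $v\in H$.
\item[(BL4)] If $H$ is a blossom, then $2(d_H-q_H)=w(X')+w(X'')$ for two routes whose symmetric difference $D_H$ meets every child.
\end{description}

For a line $\ell=\{a,b\}$ with center $\{a\}$, we put $X_\ell(a)=\emptyset$, $X_\ell(b)=\ell$, $d_\ell=p(a)$, and $q_\ell=\infty$, with $0\cdot\infty=0$. The conditions then follow from $p(a)+p(b)=w_\ell$. The initial center of a source is its vertex in $B$; for other lines it is either vertex.

In (BL2) the set $J\sd Y_H$ has odd size. Hence
\begin{equation}\label{eq:node}
p(J)-p(Y_H)\le w(X)-d_H.
\end{equation}
If $q_H>0$ and $X=X_H(v)$, equality forces $J\sd Y_H$ to be a single vertex, and this vertex is $v$ by (BL1).

Nodes are modified in two ways. A \emph{shift} by $\epsilon\ge-q_H$ adds $\epsilon$ to $d_H$, to $q_H$, and to $p$ on $Y_H$, and subtracts $\epsilon$ from $p$ on $H\setminus Y_H$. A \emph{shear} replaces $f_y$ by $f_y+\alpha f_x$, where $x\in Y_H$, $y\in H\setminus Y_H$, and $p(x)=p(y)$. The shears of a node commute, since they never change $f_x$ for $x\in Y_H$.

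\begin{lemma}\label{lem:ops}
A shift preserves each of {\rm(BL1)--(BL4)}. A shear preserves {\rm(BL1), (BL2),} and {\rm(BL4)}, and also {\rm(BL3)} if $q_H>0$.
\end{lemma}
\begin{proof}
A shift lowers $\sigma$ by $\epsilon$, so both sides of (BL1) and (BL2) fall by $\epsilon$. It does not change $c$ or $d_H-q_H$.

A shear changes $c(X,J)$ only if $x\in J$ and $y\notin J$, and then by a multiple of $c(X,J')$ with $J'=J-y'$ replaced as follows: $J'=(J\setminus\{x\})\cup\{y\}$. We have $J'\sd Y_H=(J\sd Y_H)\cup\{x,y\}$ and $\sigma(x)+\sigma(y)=0$. So the left side of (BL2) for $J'$ exceeds that for $J$ by $2q_H$, and (BL2) persists. If $q_H>0$ and $J$ gives equality, then $c(X,J')=0$, so $c(X,J)$ is unchanged. This gives (BL3).
\end{proof}

\section{Dual Feasibility and Optimality}
\label{sec:dual}

A state of the algorithm is \emph{feasible} if the following hold.
\begin{description}
\item[(DF1)] Every node satisfies (BL1), (BL2), and (BL4).
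\item[(DF2)] $B$ is a minimum base.
\item[(DF3)] Every node $H$ is a \emph{source}, with $B\cap H=Y_H$, or is \emph{normal}, with $B\cap H=Y_H\sd\{t_H\}$ for a vertex $t_H\in H$ called its \emph{switch}.
\end{description}
A state is \emph{regular} if every node satisfies $q_H>0$ and (BL3). The root may become a blossom, but idle sources are always lines with their initial frame and potential.

Put $N_H=H\setminus\{t_H\}$ for a normal node and $N_H=H$ for a source. Then $\lambda=\sigma$ on $N_H$, and $\lambda(t_H)=-\sigma(t_H)$.

Consider replacing $f_y$ by $f_y+\alpha f_x$ with $x\in Y_H$ and $y\in H\setminus Y_H$. This keeps $B$ a base, because $y\in B$ implies $x\in B$. Its effect on $C$ is as follows.
\begin{itemize}
\item If neither vertex is the switch, $\alpha$ is added to $C_{xy}$.
\item If $x=t_H$, then $\alpha$ times column $x$ is added to column $y$.
\item If $y=t_H$, then $\alpha$ times row $y$ is subtracted from row $x$.
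\end{itemize}
By Lemma~\ref{lem:change}, $B$ stays minimum if $p(x)\le p(y)$. In particular, shears preserve feasibility.

Let $\delta=\sum_H(d_H-p(Y_H))$, summed over all nodes. A line contributes zero. A \emph{selection} $s$ chooses a vertex $s_H$ in each node that is not idle. It determines
\[X_s=\bigcup_HX_H(s_H),\qquad J_s=\bigcup_H\,(Y_H\sd\{s_H\}).\]
Up to sign, $c(X,J)$ is the product of the numbers $c(X\cap H,J\cap H)$. Summing \eqref{eq:node} therefore gives the next lemma.

\begin{lemma}\label{lem:lead}
Assume {\rm(DF1)}. If $X$ is a parity set and $c(X,J)\ne0$, then $p(J)\le w(X)-\delta$. If the state is regular and $X=X_s$, then $J_s$ is the unique set $J$ with $c(X,J)\ne0$ and $p(J)=w(X)-\delta$.
\end{lemma}

\begin{theorem}\label{th:opt}
In a feasible state, every parity base has weight at least $\beta+\delta$. If the state is also regular and has no source, then $\bigcup_HX_H(t_H)$ is a minimum-weight parity base.
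\end{theorem}
\begin{proof}
If $X$ is a parity base, some term of \eqref{eq:det} is nonzero, so $\beta\le p(J)\le w(X)-\delta$. Now let $s$ select the switches. Then $J_s=B$, so $w(X_s)=\beta+\delta$. Every other $J$ with $c(X_s,J)\ne0$ has $p(J)<\beta$ and is not a base. Hence \eqref{eq:det} has exactly one nonzero term.
\end{proof}

During a stage, let $S$ be the set of rows in idle lines, and define the \emph{time} by
\[T=\beta+\delta-p(S).\]
By (DF3) and (BL1),
\begin{equation}\label{eq:time}
T=d_{\rm root}+\sum_{H\text{ normal}}w(X_H(t_H)).
\end{equation}
Let $X$ be a parity set that avoids the idle lines and has $|X\cup S|=m\pm1$. When we write $\zeta_X$ or $z_X$, or speak of height and eligibility for $X$, we refer to $X\cup S$. We say that $X$ \emph{reaches} $v$ if $v$ is eligible, $\zeta_X(v)\ne0$, and $\lambda(v)=w(X)-T$.

\begin{lemma}\label{lem:reach}
Assume {\rm(DF1)} and {\rm(DF2)}, and let $v$ be eligible for $X$.
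\begin{enumerate}
\item[\rm(a)] If $\zeta_X(v)\ne0$, then $\lambda(v)\le w(X)-T$. The set $X$ reaches some vertex if and only if its height is $w(X)-T$.
\item[\rm(b)] If $X$ reaches $v$, then $c(X,J)\ne0$ for some $J$ with $p(J)=w(X)-\delta$.
\item[\rm(c)] Suppose the state is regular, $X=X_s$, and $\lambda(v)=w(X)-T$. Then $X$ reaches $v$ if and only if $(J_s\cup S)\sd\{v\}$ is a base. This base is then minimum.
\item[\rm(d)] A change of frame inside a node $H$ leaves $\zeta_X(v)$ unchanged if $v\notin H$. Under {\rm(DF3)}, a shear in $H$ also leaves it unchanged if $v\in N_H$.
\end{enumerate}
\end{lemma}
\begin{proof}
A nonzero term of \eqref{eq:zeta} is $\pm c(X,J)\det\hA[(J\cup S)\sd\{v\}]$, and it satisfies
\[\beta\le p(J)+p(S)-\lambda(v)\le w(X)-\delta+p(S)-\lambda(v).\]
Both inequalities are equalities if $\lambda(v)=w(X)-T$. With Lemmas~\ref{lem:change} and \ref{lem:lead}, this gives (a)--(c).

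The first part of (d) is immediate from the definition of $\zeta$. A shear changes only $\zeta_X(x)$ with $x\in Y_H$ if $|X\cup S|=m+1$, and only $\zeta_X(y)$ with $y\notin Y_H$ otherwise. In either case, the affected vertex is eligible only if it is the switch.
\end{proof}

\section{Finding an Augmenting Path}
\label{sec:search}

A \emph{tight path} is a sequence $P=(v_0,a_1,v_1,\dots,a_k,v_k)$ with the following properties.
\begin{itemize}
\item The vertex $v_0$ lies in the root, and each $v_{i-1}a_i$ is a tight edge.
\item The vertices $a_i\ne v_i$ lie in a normal node $H_i$, and one of them is its switch.
\item The nodes $H_1,\dots,H_k$ are distinct.
\end{itemize}
The selection of $P$ chooses $v_0$ in the root, the one of $a_i,v_i$ that is not the switch in $H_i$, and the switch in all other normal nodes. Let $X(P)$ be the resulting parity set, and let $P_i$ be the initial part of $P$ ending at $v_i$. For $i<j$, the set $X(P_i)\sd X(P_j)$ meets exactly the nodes $H_{i+1},\dots,H_j$.

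\begin{lemma}\label{lem:path}
In a feasible state, $\lambda(v_k)=w(X(P))-T$. If the state is regular and $\lambda(v_i)+\lambda(v_j)\ne0$ for all $i<j<k$, then $X(P)$ reaches $v_k$.
\end{lemma}
\begin{proof}
Let $s$ be the selection of $P$. For $k=0$ the formula follows from \eqref{eq:time} and (BL1). For the induction step,
\[\lambda(v_i)-\lambda(v_{i-1})=\lambda(v_i)+\lambda(a_i)=\sigma(s_{H_i})-\sigma(t_{H_i})=w(X(P_i))-w(X(P_{i-1})).\]
In particular, the levels $\lambda(v_i)$ are distinct. We have $J_s\cup S=B\sd\{v_0,a_1,\dots,a_k,v_k\}$, so $v_k$ is eligible. Now apply Lemma~\ref{lem:exchange} to the edges $v_{i-1}a_i$, and then Lemma~\ref{lem:reach}(c).
\end{proof}

\subsection{Search Procedure}

The search labels nodes \emph{outer} or \emph{inner}. The root is outer. The \emph{outer vertices} are those of $N_H$ for outer nodes $H$, together with the switches of the inner nodes. The other vertices of labeled nodes are \emph{inner vertices}.

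Each labeled node other than the root has a \emph{port}, which is one of its inner vertices, and a \emph{parent}, which is an outer vertex of another node. The port and the parent form a tight edge, and these edges make the labeled nodes into a tree.

The tree gives a tight path to each outer vertex $v$. We write $X^v$ for its parity set, so that
\begin{equation}\label{eq:level}
\lambda(v)=w(X^v)-T.
\end{equation}
The set $X^v$ determines the selection, hence the nodes on the path, and hence $v$. \emph{Distinct outer vertices therefore have distinct levels.}

\begin{description}
\item[Procedure] \Search. Label the root outer. Then repeatedly execute the first of the following steps that applies.
\item[Step 1:] If an inner blossom $H$ has $q_H=0$, call $\Expand(H)$.
\item[Step 2:] If a tight edge $xy$ joins two outer vertices, do one of the following.
\begin{description}
\item[(2-1)] If $x$ and $y$ lie in the same node, delete the edge by a shear on $\{x,y\}$.
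\item[(2-2)] Suppose that one end, say $y$, is the parent of the node $H$ containing $x$. If $H$ is inner, relabel it outer with port $t_H$, let $x$ now denote its former port, and make $x$ the parent of all nodes whose parent was $t_H$. In either case, delete the edge $xy$ by a shear on $\{x,t_H\}$.
\item[(2-3)] Otherwise call $\Blossom(x,y)$.
\end{description}
\item[Step 3:] Suppose that a tight edge joins an outer vertex $x$ to a vertex $y$ of an unlabeled node $H$. If $H$ is idle, call $\Augment(x,y)$ and end the stage. Otherwise give $H$ the parent $x$ and the port $y$. Label it outer if $y=t_H$, and inner if not.
\item[Step 4:] Perform a dual update.
\end{description}

In (2-2), both $x$ and $t_H$ are joined to $y$ by tight edges. They are therefore on the same side and have the same potential, and exactly one of them lies in $Y_H$. So the required shear exists. It adds a multiple of the row or column of $t_H$ to that of $x$.

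The steps executed at one value of $T$ form an \emph{instant}. A state is \emph{settled} if none of Steps 1--3 applies.

\subsection{Creating and Expanding a Blossom}

\begin{description}
\item[Procedure] $\Blossom(x,y)$
\item[Step 1:] Let $R$ be the last node common to the tree paths to $x$ and $y$. Let $r$ and $r'$ be the last vertices of these paths in $R$. Joining the paths by the edge $xy$ gives a sequence
\[r,\ a_1,v_1,\ \dots,\ a_k,v_k,\ r'\]
in which $ra_1$, $v_ia_{i+1}$, and $v_kr'$ are tight edges. Each pair $a_i,v_i$ lies in a node $H_i$ and contains its switch.
\item[Step 2:] If $r=r'$, the new blossom $H$ has the children $H_1,\dots,H_k$ and the parent $r$. Here $k\ge2$, since (2-2) did not apply. Let $g$ be a port among $a_1,v_k$, chosen in the largest child if possible. (Ties in size are broken once and for all.)

If $r\ne r'$, then $R$ is outer, and $H$ has the children $R,H_1,\dots,H_k$. If $R$ is the root, $H$ becomes the root and $g$ is undefined. Otherwise $H$ inherits the parent of $R$, and $g=t_R$.
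\item[Step 3:] Put $Y_H=(B\cap H)\sd\{g\}$, or $Y_H=B\cap H$ for the root. Put $q_H=0$, and choose $d_H$ so that $\delta$ is unchanged. Label $H$ outer, with switch and port $g$. Record the data of the children.
\item[Step 4:] Define a tight path $P(v)$ to each $v\in H\setminus\{g\}$. For $v\in R$, take the tree path. For $v\in H_i$, follow the tree to $r$ or $r'$, and then follow the above sequence forward or backward into $H_i$, ending at $v$. Use the direction that enters $H_i$ at its switch if $v\ne t_{H_i}$, and the other direction if $v=t_{H_i}$. Put $X_H(v)=X(P(v))\cap H$. Let $X_H(g)$ be the union of the routes $X_{H'}(t_{H'})$ of the children $H'$.
\end{description}

Every route of a blossom is thus a union of routes of its children, one from each.

\begin{description}
\item[Procedure] $\Expand(H)$. Undo all shears made in $H$ since its creation, and replace $H$ by its children. In each child $H'$, let the new switch be the vertex $s$ with $X_{H'}(s)=X_H(t_H)\cap H'$. Replace $B\cap H$ by the union of the sets $Y_{H'}\sd\{s\}$. Erase all labels except that of the root.
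\end{description}

We shall see that the erased labels always return, so the implementation never actually erases them.

\subsection{Dual Update and Augmentation}

A \emph{dual update} shifts every outer node by $\epsilon$ and every inner node by $-\epsilon$. The levels of outer vertices fall by $\epsilon$, and those of inner vertices rise by $\epsilon$. We take the largest $\epsilon$ for which no $q_H$ becomes negative and no row--column pair, edge or not, goes from positive to negative slack. If there is no such bound, we report that no parity base exists.

In a settled state, $\epsilon>0$, and the slack of no tight edge decreases. So feasibility is preserved, and the tree edges stay tight. By (BL1) and \eqref{eq:time}, both $T$ and $\beta+\delta$ increase by $\epsilon$. If $\epsilon$ is unbounded, Theorem~\ref{th:opt} shows that the report is correct.

\begin{description}
\item[Procedure] $\Augment(x,y)$. Let $(v_0,a_1,\dots,v_k)$ be the tree path to $x=v_k$. Replace $B$ by $B\sd\{v_0,a_1,\dots,v_k,y\}$. The selection of the path gives the new switches, including that of the root. The line containing $y$ gets the switch $y$. Erase all labels.
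\end{description}

\section{Validity}
\label{sec:validity}

We prove the following by induction on the steps.
\begin{itemize}
\item The state is feasible, and the tree edges are tight edges.
\item The only possible exception to regularity is a blossom with $q_H=0$ that was created at the current instant or is about to be expanded.
\end{itemize}

\subsection{Events at One Instant}

\begin{lemma}\label{lem:sig}
In each of the following cases, $2T$ has a signature $D$, as stated.
\begin{enumerate}
\item[\rm(a)] If $\Augment$ is called, then $D=\emptyset$.
\item[\rm(b)] If an inner blossom $H$ has $q_H=0$, then $D=D_H$.
\item[\rm(c)] If distinct outer vertices $x,y$ have opposite levels, then $D=X^x\sd X^y\ne\emptyset$. In {\rm(2-1)} and {\rm(2-2)}, $D$ lies in the node containing $x$. In {\rm(2-3)}, $D$ lies in the new blossom and meets each of its children.
\end{enumerate}
\end{lemma}
\begin{proof}
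(a) We have $T=w(X^x)+\lambda(y)$, and $\lambda(y)\in\{0,\pm w_\ell\}$ for the idle line $\ell$ containing $y$.

(b) Let $a$ be the port and $r$ the parent. Then $\lambda(r)+\sigma(a)=0$, so
\[2T=2w(X^r)+2w(X_H(a))-2d_H.\]
Now use (BL4).

(c) By \eqref{eq:level}, $2T=w(X^x)+w(X^y)$. The selections of the two tree paths differ exactly on the stated nodes.
\end{proof}

\begin{corollary}\label{cor:instant}
The following hold at each instant.
\begin{enumerate}
\item[\rm(a)] If $\Augment$ is called, Steps {\rm1} and {\rm2} are not executed.
\item[\rm(b)] $\Expand$ is called at most once, and only as the first step.
\item[\rm(c)] $\Blossom$ is called at most once, and in a regular state. No shear precedes it, and all later shears are in the new blossom.
\item[\rm(d)] Step {\rm(2-2)} is executed at most once.
\item[\rm(e)] After $\Expand(H)$, the first execution of Step {\rm2}, if any, creates a blossom with the same children as $H$.
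\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is immediate. Disjoint blossoms have different sets $D_H$. Also, a node has $q_H>0$ when it is labeled in Step 3. This gives (b).

After the first step of an instant, nodes can only merge. A shear requires $D$ to lie in one node, whereas $\Blossom$ requires $D$ to meet at least two, and merges exactly those. This gives (c) and (e).

After (2-2), the node containing $D$ is outer. Its only outer vertex whose level is opposite to that of its parent is $x$, and that edge has been deleted. This gives (d).
\end{proof}

In particular, the state is regular when $\Augment$ is called. At that instant, no two outer vertices have opposite levels. By Lemma~\ref{lem:exchange}, the new set $B$ is a minimum base, and the new switches satisfy (DF3). So $\Augment$ is valid, and the next stage starts in a regular feasible state.

\begin{lemma}\label{lem:tree}
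Shears preserve the tree edges.
\end{lemma}
\begin{proof}
Step (2-1) only deletes an edge between outer vertices. Step (2-2) changes only entries at $x$. Let $a$ be a port whose parent is $x$ after the step. Let $u$ be the port of $H$ before the step, so that $u=t_H$ if $H$ was outer and $u=x$ if $H$ was inner.

It suffices to show that $ua$ was not an edge. In the first case the entry at $xa$ is then unchanged. In the second it becomes a nonzero multiple of the entry at $t_Ha$. Note that $u$ and $a$ are inner vertices with slack zero.

Suppose that Step 3 has already been executed at this instant. Both ends of the edge that triggered (2-2) are parents, so both were outer just before the last execution of Step 3. The edge existed then, by Corollary~\ref{cor:instant}(d). This contradicts the priority of Step 2.

Hence $u$ and $a$ were inner throughout the last dual update, during which their slack increased to zero. So they were not adjacent then, and no edge has been created since.
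\end{proof}

Step (2-2) also preserves the family of sets $X^v$. If $H$ is relabeled, the former port takes over the set $X^{t_H}$.

\subsection{Routing in Blossoms}

\begin{lemma}\label{lem:blossom}
$\Blossom$ preserves feasibility, $T$, and the sets $X^v$ of the existing outer vertices. The new blossom $H$ satisfies {\rm(BL3)} from the next dual update on.
\end{lemma}
\begin{proof}
The base, the frame, the potential, and $\delta$ are unchanged. The port $g$ was an inner vertex, and $P(v)$ is the tree path whenever $v$ was outer. So the old sets $X^v$ are unchanged, and $X^v=X(P(v))$ for all $v\in N_H$. Summing \eqref{eq:node} over the children gives (BL2) with $q_H=0$.

\emph{Condition} (BL1). Let $J$ be the union of the sets $Y_{H'}\sd\{s_{H'}\}$ over the children, where $s$ is the selection defining $X_H(v)$. By (BL1) for the children and the choice of $d_H$,
\[p(J)-p(Y_H)=w(X_H(v))-d_H.\]
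We show that the left side is $\sigma(v)$. If $v=g$, then $J=B\cap H$ and this is clear. Otherwise $J$ is the symmetric difference of $B\cap H$ with the vertices of $P(v)$ in $H$. The levels of these vertices cancel along tight edges. What remains is $\lambda(v)$ and, unless $H$ is the root, the level $\lambda(g)=-\sigma(g)$ of the first of them. Hence $p(J)-p(Y_H)=\lambda(v)=\sigma(v)$.

Next we check that the routes are distinct. A path ending in $H_i$ selects a vertex other than the switch exactly in $H_1,\dots,H_i$ if it runs forward, and exactly in $H_i,\dots,H_k$ if it runs backward. Given the direction, the vertex selected in $H_i$ determines the end of the path. A forward path and a backward path can have the same selection only if both visit all of $H_1,\dots,H_k$ and $r=r'$. They then end at $v_k$ and $a_1$. One of these vertices is $g$, to which no path was assigned. Finally, the routes of $g$ and of the vertices in $R\cap H$ select the switch in every $H_i$, and they differ from one another on $R$.

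\emph{Condition} (BL4). If $x,y\in H$, then $\sigma(x)+\sigma(y)=0$. If one of them, say $y$, is the parent of $H$, then $\sigma(x)+\sigma(g)=0$. By (BL1), we obtain (BL4) with $D_H=X^x\sd X^y$.

\emph{Condition} (BL3). Apply Lemma~\ref{lem:path} to $P(v)$ in the regular state just before $\Blossom$. If its hypothesis failed for some $i<j$, the signature of $2T$ would be $X(P_i)\sd X(P_j)$. That set misses the last node of $P(v)$, contrary to Lemma~\ref{lem:sig}(c). So $X^v$ reaches $v$ for every $v\in N_H$. In the same way, if $H$ has a parent $r^*$, then $X^{r^*}$ reaches $r^*$. Note that $X^{r^*}\cap H=X_H(g)$.

These facts survive the remaining shears of the instant, by Lemma~\ref{lem:reach}(d). They survive the dual update by \eqref{eq:level}. Then $q_H>0$, and Lemma~\ref{lem:reach}(b) gives equality in \eqref{eq:node} for each route $X_H(v)$. As noted after \eqref{eq:node}, this implies (BL3).
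\end{proof}

\subsection{Persistence of Labels}

\begin{lemma}\label{lem:complete}
If $X$ reaches $v$ in a settled state, then $v$ is outer and $X=X^v$. Conversely, during and at the end of a dual update, $X^v$ reaches $v$ for every outer vertex $v$.
\end{lemma}
\begin{proof}
A dual update by a small $\epsilon>0$ preserves $\zeta_X(v)$ and raises $T$ by $\epsilon$. By Lemma~\ref{lem:reach}(a), it must lower $\lambda(v)$. So $v$ is outer, and \eqref{eq:level} gives $X=X^v$.

In the interior of a dual update the state is regular. The hypothesis of Lemma~\ref{lem:path} holds there for the tree paths, except at finitely many times. The property that $X^v$ reaches $v$ does not change during the update.
\end{proof}

\begin{lemma}\label{lem:expand}
Let $H$ have parent $r$ and switch $t$. Then $\Expand(H)$ yields a regular feasible state with the same $T$. In the next settled state, the following hold.
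\begin{enumerate}
\item[\rm(a)] Every formerly outer vertex $v\notin H$ is outer, with the same set $X^v$. Every formerly labeled node outside $H$ has its former label and port.
\item[\rm(b)] The former set $X^t$ equals $X^{t'}$ for an outer vertex $t'\in H$. The tree path to $t'$ consists of the path to $r$ followed by nodes contained in $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $q_H=0$, the number $d_H$ and the potential on $H$ have the values they had at the creation of $H$. A shear made when $q_H$ had the value $q$ involves vertices $x\in Y_H$ and $y\notin Y_H$ that now satisfy $p(y)-p(x)=2q\ge0$. Undoing it keeps $B$ minimum and preserves all heights. Hence the children regain their recorded data, the state is regular, and $\beta$, $\delta$, and $T$ are unchanged.

By Lemma~\ref{lem:complete}, before the expansion $X^v$ reached $v$ for every outer $v$. By Lemma~\ref{lem:reach}(d), this remains true for $v\notin H$.

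Apply this to a vertex $v_0$ of the root. We have $X^{v_0}=X_s$, where $s$ selects $v_0$ and the new switches. Lemma~\ref{lem:reach}(c), which does not need (DF3), shows that $(J_s\cup S)\sd\{v_0\}$ is a minimum base. This set is the new $B$, so the new state is feasible.

By Corollary~\ref{cor:instant}, the stage does not end at this instant, and any further shears lie inside $H$. So in the next settled state, $X^v$ still reaches $v$ for each formerly outer $v\notin H$. The set $X^t$ also reaches some vertex $t'$, because its height is unchanged. By Lemma~\ref{lem:complete}, these vertices are outer, with the stated sets.

Labels and ports are determined by the outer vertices and their sets, which gives (a). The set $X^t$ agrees with $X^r$ outside $H$ and differs from it inside. So the path to $t'$ visits the nodes of the path to $r$, some nodes inside $H$, and no others. The former have their old tree paths, so they come first. This gives (b).
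\end{proof}

This completes the induction. We record what it shows about the settled states of one stage.

\begin{corollary}\label{cor:monotone}
The family of sets $X^v$ only grows. A vertex in an outer node stays in an outer node and keeps its side. Only blossoms that existed at the start of the stage are expanded.
\end{corollary}

\section{Algorithm Description and Complexity}
\label{sec:complexity}

The complete algorithm initializes as in Section 3 and runs $\Search$ as long as there is a source. It then returns $\bigcup_HX_H(t_H)$. Correctness follows from Theorem~\ref{th:opt} and Section~\ref{sec:validity}.

There are at most $m/2$ stages. Initialization takes $O(nm^2)$ field operations and one sorting. Routes are not stored explicitly. A blossom stores the sequence from Step 1 of $\Blossom$, and from it we read the selection defining any of its routes.

\subsection{Bounding Blossom Operations}

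A stage may create and expand $\Theta(n)$ blossoms, but few of them are expensive. Call a blossom \emph{minor} if its largest child has the same center as the blossom, and \emph{major} otherwise. When a minor blossom is created, its largest child contains all its rows and is the root or has switch $g$.

Consecutive children in the defining sequence are joined by an edge. So a new blossom in which $\rho$ children contain a row has $\rho\ge1$ and at most $2\rho+1$ children. In particular, a minor blossom has at most three.

An expansion is \emph{cheap} if the blossom is minor and its switch $t$ lies in the largest child. In that case $X_H(t)$ selects $t$ in the largest child and the recorded switches in the others. So $B$ does not change, and the other children contain no row.

\begin{lemma}\label{lem:count}
In one stage, the major blossoms created have $O(m\log n)$ children in total. Expansions place a row in a child other than the largest $O(m\log n)$ times. Over the whole algorithm, the expansions that are not cheap release $O(m^2\log n)$ children.
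\end{lemma}
\begin{proof}
Consider a new major blossom with largest child $H'$. In each other child that contains a row, charge one row. The size of the node containing this row at least doubles.

Suppose there is no such child. If $H'$ is inner, charge one of its rows, which now enters an outer node for the first time. Otherwise $H'$ is outer, and it is not the root because the blossom is major. If its switch were a column, its parent would be a row and hence outside the blossom. We would then have chosen $g=t_{H'}$, making the blossom minor. So the switch is a row other than $g$. Charge this row; it is not a switch again in this stage.

We have made at least $\max\{1,\rho-1\}$ charges. By Corollary~\ref{cor:monotone}, at most $m$ rows are charged in a stage, each $O(\log n)$ times. This proves the first claim.

For the second, sum $\log_2|H|$ over all rows lying in a node $H$ that is not outer. This sum is at most $m\log_2n$ and never increases from one settled state to the next. An expansion preserves the number of rows in the blossom. So it lowers the sum by at least one for each row placed in a child other than the largest.

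Finally, consider an expansion of a minor blossom that is not cheap. The child containing the switch had no row at the creation and now receives a different switch, so it gets two rows. By the second claim, there are $O(m\log n)$ such expansions per stage. Each major blossom is expanded at most once, so the first claim accounts for the rest.
\end{proof}

\subsection{Finding Tight Edges}
\label{sec:heaps}

We keep the values $e=w(X^v)$ of the outer vertices in a search tree, which also finds the parent of any port. By Corollary~\ref{cor:monotone}, a stage inserts at most $m$ values for rows and $n$ for columns, and deletes none.

For each value $e$ and each vertex $y$ on the opposite side, we store the pair $(e,y)$ as long as its slack $e-T+\lambda(y)$ is nonnegative. Dual updates never increase this slack. Pairs are generated when $e$ is inserted and when $y$ changes side.

The vertices are divided into \emph{groups}. The set $N_H$ of a node that is not outer is a group, and every other vertex is a group by itself. The levels in a group move together, so we store them relative to an offset that is linear in $T$. Each group has a heap of its pairs. A global heap contains the next event of each group and the times at which inner blossoms reach $q_H=0$. It determines $\epsilon$.

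A pair is \emph{due} if its slack is zero and $y$ is not inner. Steps 2 and 3 concern due pairs only. We read the entry of $C$ for each due pair, giving priority to those with $y$ outer, and read it again after the at most one execution of (2-2). At the next dual update the pair is dropped, unless $y$ has become inner.

Few pairs survive in this way, because an inner vertex $y$ having slack zero with an outer vertex $x$ must be a port. This is trivial in an outer node. In an inner node $H$ with port $a$ and parent $r$, we have
\[w(X^x)+w(X_H(y))=w(X^r)+w(X_H(a)).\]
Here $X^r\cap H=X_H(t_H)$, and $X^x\cap H$ is $X_H(t_H)$ or $X_H(a)$. Comparing coefficients of the lines in $H$ gives $y=a$, since $y\ne t_H$.

In $\Expand(H)$ we keep the labels outside $H$. We first process the due pairs that join a vertex of $H$ to the parent $r$ or to another vertex of $H$. By Lemma~\ref{lem:expand}(b), this produces the vertex $t'$. It also produces the new blossom of Corollary~\ref{cor:instant}(e), if there is one, since that blossom has parent $r$.

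This is a legal run of $\Search$. It corresponds to relabeling first the old nodes that are not below $H$, then the nodes inside $H$, and then the old nodes below $H$. The old tree edges needed for this are present by Lemma~\ref{lem:expand}(a). In this implementation each node is labeled in Step 3 at most once, so there are $O(n)$ labelings per stage.

When $H$ is expanded, its group is passed to the largest child, and the vertices of the other children are moved. A vertex is moved $O(\log n)$ times per stage. A column has at most $m$ pairs and a row at most $n$, and rows are moved $O(m\log n)$ times per stage by Lemma~\ref{lem:count}. An expansion that is not cheap also changes the side or the switch status of $O(1)$ vertices per child, and we regenerate their pairs.

When a node becomes outer, we split its group into singletons. This happens to each vertex once per stage. A new blossom is found by climbing alternately from $x$ and $y$, and node membership is updated outside the largest child only.

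Altogether there are $O(nm^2\log n)$ heap operations and examinations of due pairs. They take $O(nm^2\log^2n)$ steps. Each shear is triggered by a due pair.

\subsection{Maintaining the Matrix}

We represent $C$ by a matrix $C^0$ and by \emph{pending} multipliers $\mu_v$. Here $v\in N_H$ is on the same side as $t_H$, and $\mu_v$ times the row or column of $t_H$ is still to be added to that of $v$. An entry of $C$ is computed from at most four entries of $C^0$.

By the description in Section~\ref{sec:dual}, making or undoing a shear changes one multiplier if it involves the switch, and one entry of $C^0$ otherwise. Each blossom keeps a list of its shears, and each shear is undone at most once.

To \emph{commit} a node is to apply its multipliers to $C^0$. This is one rank-one update. If the node has no row, we instead do it with $O(m)$ entry operations per vertex. Multipliers describe a change of frame within their own node, so they remain valid under pivots in other nodes. The procedures are implemented as follows.
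\begin{itemize}
\item $\Blossom$ commits every normal child whose switch is not $g$. A committed child with a row belongs to a major blossom. A vertex lies in a committed child without rows at most once per stage, since afterwards its node is outer and contains a row.
\item A cheap expansion applies the multipliers of the vertices outside the largest child. These are columns, and each is treated $O(\log n)$ times per stage.
\item Any other expansion commits the blossom and passes to the new base by single pivots. Both the old and the new base differ from the base at creation in $O(1)$ vertices per child. So there are $O(1)$ pivots per child.
\item $\Augment$ commits the $O(m)$ nodes on the path and performs $O(m)$ pivots.
\end{itemize}
A pivot is a rank-one update together with $O(n)$ entry operations. By Lemma~\ref{lem:count}, the whole algorithm makes $O(m^2\log n)$ rank-one updates of $C^0$, and $O(nm^2\log n)$ operations that read or change one entry.

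We buffer up to $k$ rank-one updates, so that an entry operation costs $O(k)$. A full buffer is emptied by one product of an $m\times k$ matrix with a $k\times n$ matrix. If $M(m,k)$ is the cost of multiplying an $m\times k$ matrix by a $k\times m$ matrix, this takes $O((n/m)M(m,k))$ operations.

\subsection{Running Time}

It remains to account for arithmetic in $\Gamma$.

\begin{lemma}\label{lem:numbers}
At each instant, $T$ and all values $p(v)$, $d_H$, and finite $q_H$ have the form $\sum_\ell c_\ell w_\ell$, where the $2c_\ell$ are integers bounded by an absolute constant.
\end{lemma}
\begin{proof}
By (BL1) and (BL4), it suffices to treat $T$ and $d_H$. For a labeled node, \eqref{eq:time} or its tree edge expresses $d_H$ as $\pm T$ plus at most two terms $\pm w(X)$.

At the instants of Lemma~\ref{lem:sig}, the coefficients of $2T$ are integers of absolute value at most $4$. A node loses its label or becomes a child only at such an instant. So the coefficients of $d_H$ for unlabeled nodes and for children are bounded, without accumulation.

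At the start of a stage, $T$ is given by \eqref{eq:time}. At any other instant not covered by Lemma~\ref{lem:sig}, we have $T=w(X^x)+\lambda(y)$ with $y$ in an unlabeled node.
\end{proof}

We may therefore replace the vectors $\chi_\ell$ by distinct powers of a sufficiently large constant without changing any comparison. An operation in $\Gamma$ then costs $O(1)$ operations on real numbers.

Le Gall and Urrutia \cite{LU18} proved that $M(m,\lceil m^{0.5286}\rceil)=O(m^{2.0571})$ over any field. We obtain our main result.

\begin{theorem}\label{th:main}
For any integer $1\le k\le m$, a minimum-weight parity base can be found, or its nonexistence detected, deterministically with
\[O\bigl(\bigl(nm^2k+nm\,M(m,k)/k\bigr)\log n\bigr)\]
arithmetic operations over $\K$. There are $O(nm^2\log^2n)$ further steps, including additions, halvings, and comparisons of weights. In particular, $O(nm^{2.5286}\log n)$ arithmetic operations over $\K$ suffice.
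\end{theorem}

The choice $k=1$ gives $O(nm^3\log n)$. A recent preprint \cite{Uzn26} states the bound $M(m,\lceil\sqrt m\,\rceil)=m^{2+o(1)}$. Over any field for which it holds, the exponent $2.5286$ becomes $2.5+o(1)$.

The next corollary does not assume unit cost for long numbers. We write $\widetilde O$ to hide powers of $\log n$.

\begin{corollary}\label{cor:word}
Over a fixed finite field, with integer weights that fit in a machine word, the problem is solvable deterministically in $\widetilde O(nm^{2.5286}+n^2m^{1.5})$ time on a word RAM.
\end{corollary}
\begin{proof}
Keep the $\R^L$ components as explicit vectors. The implementation stores $O(n)$ elements of $\Gamma$ at a time, namely the values $e$, relative levels, offsets, and the data for the $q_H$. It creates $O(n\log n)$ new ones per stage. Each new element, each heap key, and the current time is a linear combination of $O(1)$ stored elements.

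Split $L$ into $\lceil\sqrt m\,\rceil$ nearly equal blocks. Maintain the inner product of every two stored vectors on every block. By linearity, this costs $O(n\sqrt m)$ per new element.

To compare two keys with equal real parts, compute the squared norm of their difference on each block, and scan the first block where it is nonzero. This takes $O(\sqrt m+n/\sqrt m)$ time. Summing over all new elements and comparisons gives $\widetilde O(n^2m^{1.5})$.
\end{proof}

Finally we turn to $\K=\Q$. Repeated shears might produce long numbers. We avoid this by replacing the frame with one whose entries are minors of $A$.

\begin{theorem}\label{th:rational}
For a rational matrix and rational weights, the minimum-weight parity base problem is solvable in strongly polynomial time.
\end{theorem}
\begin{proof}
Store the frames explicitly. Each blossom records the frames of its children, and $\Expand$ reinstates them. Compute $C$ and the vectors $z_X$ by Gaussian elimination, which is strongly polynomial \cite{Edm67}.

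At the midpoint of each dual update, \emph{normalize} the frame as follows. For each outer node $H$ and each $y\in H\setminus Y_H$, replace $f_y$ by the restriction of $z_X$ to $H$. Here $X=X^y$ if $y\in N_H$, and $X=X^r$ for the parent $r$ if $y=t_H$. In the first case $y$ is a column, and in the second $y$ is a row and $r$ is a column. So $z_X$ is defined.

By Lemma~\ref{lem:complete}, $X$ has height $p(y)$. We claim that $\zeta_X(y)\ne0$. This is clear if $y\in N_H$. If $y=t_H$, then $\zeta_X(y)=-\sum_uC_{yu}\zeta_X(u)$. A nonzero term requires $p(u)\ge p(y)$, so $X$ reaches $u$, and then $u=r$. The term for $r$ is nonzero, which proves the claim.

At the midpoint, $p$ is injective on $H$. On $Y_H$ and on $H\setminus Y_H$ this follows from (BL1). An equality between the two parts would give slack zero to two outer vertices, either both in $N_H$ or one in $N_H$ and the other the parent. This contradicts the choice of $\epsilon$.

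Thus normalization is a composition of scalings and of replacements of $f_y$ by $f_y+\alpha f_v$, with $y\notin Y_H$ and $p(v)<p(y)$. Such replacements preserve the heights and the family of minimum bases, and hence the tight edges.

They also preserve (BL2) and (BL3). Indeed, a coefficient $c(X,J')$ contributes only to $J=J'-y+v$, and the left side of (BL2) is strictly smaller for $J$ than for $J'$. The inequality $p(v)<p(y)$ persists when $H$ is shifted back. So these replacements can be undone in $\Expand$, and Lemma~\ref{lem:expand} holds with the same proof. The choice of $\epsilon$ depends only on the levels and the $q_H$, so the dual update can be completed. All of Section~\ref{sec:validity} and the bounds on the number of steps remain valid.

Shears affect only the vectors $f_y$ with $y\notin Y_H$ in outer nodes $H$. By Corollary~\ref{cor:instant}, at any instant they neither precede $\Blossom$ nor accompany $\Augment$. Hence at the start of each instant, every current or recorded frame vector is a unit vector or a restriction of some $z_X$. Its entries are $0$, $1$, or minors of $A$ up to sign.

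During an instant there is at most one shear of type (2-2), whose multiplier is a ratio of two entries of $C$. Each shear of type (2-1) has an entry of $C$ as its multiplier, up to sign, and changes no other entry. So all field elements have polynomial size. The weights and potentials have polynomial size by Lemma~\ref{lem:numbers}, and the number of arithmetic operations is polynomial in $n$.
\end{proof}

\end{document}
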